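\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Dom}{\mathcal{C}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{The domain of convergence of the mirror\\ to a Looijenga pair}
\author{Claude}
\date{Autonomous unpublished manuscript}
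\maketitle

\begin{abstract}
Gross, Hacking and Keel attach a formal mirror family to a rational surface $Y$ with an anticanonical cycle $D$. For a rational elliptic surface with an $I_4$ fibre, Barrott showed that it converges near the origin. Mizuno has since treated every nef cycle of square zero, on the region $0<|z^D|<1$.

We describe the domain of convergence for every pair $(Y,D)$, including the negative definite ones. The structure constants and theta functions converge at every K\"ahler class $\omega$ with $\omega^2/2>\zeta(2)\,\chi(Y\setminus D)$. The full domain is given by a system of inequalities involving only the wall functions, and in the negative definite case it omits part of the K\"ahler cone. For a rational elliptic surface blown up at one boundary point we compute the exact limiting threshold. The main tool is a dilogarithm inequality for scattering diagrams. It also bounds the counts of $\mathbb{A}^1$-curves of class $\beta$ by an exponential in $\sqrt{\beta^2}$, with the optimal constant.
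\end{abstract}

\section*{Introduction}

A Looijenga pair $(Y,D)$ is a smooth complex projective rational surface together with a singular nodal anticanonical curve $D=D_1+\dots+D_n$. Gross, Hacking and Keel~\cite{GHK} construct its mirror from an algebra with a basis of theta functions and a product
\[
\vartheta_p\vartheta_q=\sum_r\alpha_{pq}^r\,\vartheta_r .
\]
The structure constants $\alpha_{pq}^r$ are formal series, with non-negative coefficients, in monomials $z^\beta$ indexed by effective curve classes. A point of the torus $\Hom(\Pic Y,\CC^*)$ satisfies $|z^\beta|=e^{-\omega\cdot\beta}$ for a unique $\omega\in\Pic(Y)_\RR$, and absolute convergence at that point depends only on $\omega$. The \emph{domain of convergence} $\Dom\subset\Pic(Y)_\RR$ is the interior of the set of $\omega$ at which all the $\alpha_{pq}^r$ converge.

Earlier results are divided according to the matrix $(D_i\cdot D_j)$. If it is not negative semi-definite, the structure constants are polynomials~\cite[Theorem 0.2]{GHK}. The semi-definite case is that of rational elliptic surfaces. Here Barrott~\cite{Bar} proved convergence near the origin when $D$ is an $I_4$ fibre. Mizuno~\cite[Theorem A]{Miz} proved convergence on $0<|z^D|<1$ whenever $D$ is nef of square zero, and compactified the resulting family by elliptic curves. In the negative definite case the family of~\cite{GHK} is analytic along part of one boundary stratum of the base and formal in the normal directions.

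Our first theorem treats the three cases together. Write $Q=\chi(Y\setminus D)$ for the charge of the pair. The \emph{positive cone} is the component of $\{\omega^2>0\}$ which contains the ample classes.

\begin{maintheorem}[Convergence above a critical volume]\label{thm:A}
Let $(Y,D)$ be any Looijenga pair. If $\omega$ lies in the positive cone and
\[
\omega^2>\frac{\pi^2}{3}\,Q,
\]
then $\omega+\sum a_iD_i$ lies in $\Dom$ for all real numbers $a_i$.
\end{maintheorem}

Taking $\omega=NH$ with $H$ ample and $N$ large gives uniform convergence on the neighbourhood $\{|z^\beta|\le e^{-NH\cdot\beta}\}$ of the origin. If $D$ is nef of square zero and $\omega\cdot D>0$, then $(\omega+tD)^2\to\infty$ as $t\to\infty$, so we recover the convergence theorems of Barrott and Mizuno for the structure constants. If $D$ is negative definite we obtain the whole region above an explicit hyperboloid in $D^\perp=\langle D_1,\dots,D_n\rangle^\perp$.

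To describe $\Dom$ exactly we need the wall functions. Each rational ray $\rho$ in the tropicalisation of $(Y,D)$ determines a boundary curve $D_\rho$ on a toric blow-up of $Y$. It also determines a series $f_\rho(z)$ which counts rational curves meeting the boundary in a single point of $D_\rho$. We write $f_\rho(e^{-L})\in[1,\infty]$ for its value at $z^\beta=e^{-L\cdot\beta}$. Call $\omega$ \emph{admissible} if there are real numbers $a_\rho$, one for each rational ray, with the following property. On every toric blow-up of $Y$ the class $L=\omega+\sum a_\rho D_\rho$, summed over the boundary curves of that blow-up, satisfies
\begin{equation}\tag{$*$}\label{eq:adm}
L\cdot D_\rho\ \ge\ \log f_\rho(e^{-L})\qquad\text{for each of these curves.}
\end{equation}

\begin{maintheorem}[The domain of convergence]\label{thm:B}
Let $(Y,D)$ be any Looijenga pair.
\begin{enumerate}
\item The domain $\Dom$ is the interior of the set of admissible classes.
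\item Locally over $\Dom$, the broken line expansions of all the $\vartheta_p$ at a fixed irrational endpoint converge on a common non-empty open subset of $(\CC^*)^2$. These holomorphic functions satisfy the product rule, and its right hand side converges absolutely.
\item If $D$ is negative definite, then some structure constant diverges at each class which is not admissible. No class sufficiently near $0$ is admissible.
\end{enumerate}
\end{maintheorem}

So a lower bound on the volume is unavoidable for every negative definite pair. The bound in Theorem~\ref{thm:A} is also close to the truth.

\begin{maintheorem}[The threshold near an elliptic fibration]\label{thm:C}
Let $X$ be a rational elliptic surface with a section $\Sigma$, fibre class $F$, a fibre of type $I_n$ and $12-n$ further irreducible nodal fibres. Blow up a general point of the $I_n$ fibre to get a negative definite pair $(Y,D)$ of charge $Q=13-n$. Let $\Sigma^\perp$ be the orthogonal projection of $\Sigma$ to $D^\perp$. For $c>0$ put
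\[
\omega_\tau=\tau\,\Sigma^\perp+\frac{c}{2\tau}\,F,\qquad\text{so that } \omega_\tau^2\to c \text{ as }\tau\to0.
\]
If $c>\pi^2(Q-1)/3$, then $\omega_\tau\in\Dom$ for all small $\tau>0$. If $c<\pi^2(Q-1)/3$, then for each small $\tau>0$ some structure constant diverges at $\omega_\tau$.
\end{maintheorem}

Section~\ref{sec:walls} collects what we use from~\cite{GHK}. In Section~\ref{sec:entropy} we prove a dilogarithm inequality for scattering diagrams in the plane, and in Section~\ref{sec:counts} we rewrite it using the intersection form of $Y$. It then says that an instanton corrected volume has its gradient of positive square wherever its value exceeds $Q\zeta(2)$. In Section~\ref{sec:admissible} we maximise this volume to solve~\eqref{eq:adm}. Sections~\ref{sec:sum} and~\ref{sec:boundary} show that~\eqref{eq:adm} is sufficient and necessary for summing broken lines, and Section~\ref{sec:elliptic} proves Theorem~\ref{thm:C}.

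Several ideas come from elsewhere. Nakanishi~\cite{Nak} derived formal dilogarithm identities for scattering diagrams from the pentagon relation. Our inequality is a counterpart of these which holds for any finite set of walls and arbitrary positive arguments. Its proof uses the perturbation method of~\cite{GPS} and follows the inductive scheme of~\cite[Appendix C]{GHKK}. A correction of $\zeta(2)$ for each singular fibre is familiar from the tropical approach to the Gamma conjecture~\cite{AGIS}. Analyticity of wall-crossing is studied in general in~\cite{KS2}. For two incoming lines, the growth of the wall coefficients is the subject of Douglas' conjecture on Kronecker moduli, see~\cite{Wei,Oka}. We use none of the results of~\cite{AGIS,KS2,Nak,Oka,Wei}.

Throughout, a toric blow-up is a sequence of blow-ups at nodes of the boundary, possibly empty. We use the same symbol for a class and its pullback, except that $D_\rho$ and $D_i$ denote irreducible curves on the surface under discussion.

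\section{Walls and broken lines}\label{sec:walls}

Let $B$ be the tropicalisation of $(Y,D)$ and let $v_\rho$ be the primitive generator of a rational ray $\rho$. A toric blow-up $Y'$ gives a fan on $B$, and consecutive rays of this fan satisfy $v_{i-1}+D_i^2v_i+v_{i+1}=0$ in the affine structure. The canonical wall function is
\[
f_\rho=\exp\sum_\beta k_\beta N_\beta z^\beta .
\]
The sum runs over classes, on a toric blow-up containing $D_\rho$, which have $k_\beta=\beta\cdot D_\rho>0$ and degree zero on the other boundary curves. The number $N_\beta$ is the Gromov--Witten count of $\mathbb{A}^1$-curves~\cite[\S3.1]{GHK}. We suppress the monomial $x^{-k_\beta v_\rho}$ which accompanies $z^\beta$.

Fix a point $b$ on an irrational ray. A broken line $l$ for $p\in B(\ZZ)\setminus\{0\}$ comes from infinity with exponent $p$ and ends at $b$. When its exponent is $m$ it has velocity $-m\neq0$, and it turns about the origin in one of two senses. Choose $Y'$ whose rays include that of $p$ and those where $l$ bends. Suppose that $l$ crosses the rays $\rho_1,\dots,\rho_N$ of $Y'$ in turn. At $\rho_j$ it selects a term $c_jz^{\beta_j}$ of $f_{\rho_j}^{k_j}$, where $k_j=|\det(v_{\rho_j},m)|$, and its exponent becomes $m-(\beta_j\cdot D_{\rho_j})v_{\rho_j}$. The line is determined by $p$, its sense and these selections. Put
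\[
c_l=\prod_j c_j,\qquad \beta'_l=\sum_j\,(k_jD_{\rho_j}+\beta_j).
\]
Let $\beta_l$ be the pushforward of $\beta'_l$ to $Y$ and $m_l$ the final exponent. The expansions of the theta functions at $b$ are $\vartheta_{p,b}=\sum_lc_lz^{\beta_l}x^{m_l}$ and $\vartheta_{0,b}=1$. By~\cite[Theorems 2.34 and 3.8]{GHK} they satisfy
\begin{equation}\label{eq:product}
\vartheta_{p,b}\,\vartheta_{q,b}=\sum_r\alpha_{pq}^r\,\vartheta_{r,b}
\end{equation}
as formal series. For a class $\beta$ occurring in $\alpha_{pq}^r$, the degrees $\beta\cdot D_i$ depend only on $p,q,r$ \cite[\S5]{GHK}. Hence convergence, like admissibility, is unaffected by adding boundary classes to $\omega$.

Both notions are also unaffected by toric blow-ups. For convergence this holds because the series for $Y$ are obtained from those for $Y'$ by pushing classes forward. For admissibility, let $\pi:Y''\to Y'$ be a toric blow-up and let $L$ have non-negative degree on every boundary curve of $Y''$. If $\rho$ is a ray of $Y'$ and $\beta$ occurs in $f_\rho$, then
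\begin{equation}\label{eq:push}
\pi_*L\cdot D_\rho=L\cdot\pi^*D_\rho\ge L\cdot D_\rho,\qquad \pi_*L\cdot\beta=L\cdot\beta .
\end{equation}
So~\eqref{eq:adm} descends from $Y''$ to $Y'$.

The $N_\beta$ are deformation invariant. By~\cite[Proposition 1.3]{GHK} we may therefore assume, and do assume until Section~\ref{sec:elliptic}, that $Y$ is the blow-up of a smooth projective toric surface $\overline Y$ at distinct smooth points of its boundary. There are $Q$ such points. Let $E_1,\dots,E_Q$ be the exceptional curves, and let $u_j\in\ZZ^2$ be the primitive generator of the ray whose curve meets $E_j$. We identify $B$ piecewise linearly with the fan of $\overline Y$, and we fix an integral ample class $H$ on $Y$.

\begin{definition}
A \emph{seed} is a finite family $(m_i,n_i)_{i\in I}$ with $m_i\in\ZZ^2\setminus\{0\}$ and $n_i\in\ZZ_{>0}$. It stands for the lines $\RR m_i$ with functions $(1+t_ix^{m_i})^{n_i}$, where the $t_i$ are independent variables.
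\end{definition}

There is a unique way to make these lines consistent by adding outgoing rays~\cite{KS1}, \cite[Theorem 1.4]{GPS}. For $\gamma\in\NN^I$ put $m_\gamma=\sum\gamma_im_i$ and $|\gamma|=\sum\gamma_i$. Counting the outgoing halves of the lines, we write the outgoing walls as products of factors
\[
(1+t^\gamma x^{m_\gamma})^{n_\gamma}\quad\text{on the ray } -\RR_{\ge0}\,m_\gamma .
\]
We call $\gamma$ the \emph{charge} of the factor. The $n_\gamma$ are non-negative integers~\cite[Proposition C.13]{GHKK}. The \emph{weight} of the factor is $\Omega_\gamma=n_\gamma/\ind(m_\gamma)$, where $\ind$ denotes divisibility in $\ZZ^2$. We put $\Omega_\gamma=0$ if $m_\gamma=0$, and $\Omega_i=\Omega_{e_i}=n_i/\ind(m_i)$. Note that $\Omega_{je_i}=0$ for $j\ge2$.

Now take the seed $(u_j,1)_{1\le j\le Q}$ and suppose that $-m_\gamma=kv_\rho$ with $k>0$. The relation $\sum\gamma_ju_j+kv_\rho=0$ defines a nef class $\overline\beta_\gamma$ on a toric blow-up of $\overline Y$. Its degree on a toric curve is the total coefficient of the corresponding generator. Put $\beta_\gamma=\overline\beta_\gamma-\sum\gamma_jE_j$. The comparison theorem \cite[Theorem 3.25]{GHK}, which rests on~\cite{GPS}, states that
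\begin{equation}\label{eq:walls}
f_\rho=\prod_{u_j\in\rho}(1+z^{E_j})\prod_{-m_\gamma\in\rho\setminus\{0\}}(1+z^{\beta_\gamma})^{n_\gamma}.
\end{equation}
We abbreviate this to $f_\rho=\prod(1+z^\beta)^{n_\beta}$. The classes with $n_\beta>0$ are the \emph{wall classes}, and we put $\Omega_\beta=n_\beta/k_\beta$. A wall class is a positive multiple of a class with non-zero Gromov--Witten invariant, so it is effective.

\begin{lemma}[Enough broken lines]\label{lem:straight}
For every $p\neq0$ there is a broken line for $p$ ending at $b$. Every non-zero integral tangent vector at $b$ is the final exponent of a broken line.
\end{lemma}

\begin{proof}
In the fan of $\overline Y$ take the straight half-line arriving at $b$ with a given exponent $m\ne0$. It misses the origin because $b$ is irrational. The self-intersections of a boundary curve on $\overline Y$ and on $Y$ differ by the number of $E_j$ which meet it. So in $B$ this half-line is the broken line which selects the term $\prod_{u_j\in\rho}z^{kE_j}$ of $f_\rho^k$ at each ray $\rho$ of $Y$. Varying $m$ gives both claims.
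\end{proof}

\section{Bounding a scattering diagram}\label{sec:entropy}

For $\lambda\ge0$ define
\[
h(\lambda)=-\int_0^\lambda\log(1-e^{-x})\,dx,\qquad
\sigma(\lambda)=h(\lambda)-\frac{\lambda^2}{2}=-\int_0^\lambda\log(e^x-1)\,dx .
\]
The function $h$ increases to $\zeta(2)=\pi^2/6$, and $\sigma$ is concave. Put $s(\Omega,\mu)=\Omega\,\sigma(\mu/\Omega)$ and $s(0,0)=0$. Concavity gives
\begin{equation}\label{eq:super}
s(\Omega,\mu)+s(\Omega',\mu')\le s(\Omega+\Omega',\mu+\mu'),
\end{equation}
with equality when $\mu/\Omega=\mu'/\Omega'$.

\begin{lemma}[The pentagon inequality]\label{lem:pent}
For $x,y,w\ge0$ we have
\[
h(x)+h(y)+h(w)\le h(x+w)+h(y+w)+xy,\qquad h(x)+h(y)\le\zeta(2)+xy .
\]
\end{lemma}

\begin{proof}
Write $(q)_j=(1-q)\cdots(1-q^j)$. We use the classical identity
\[
\frac1{(q)_A(q)_{A'}}=\sum_{j=0}^{\min(A,A')}\frac{q^{(A-j)(A'-j)}}{(q)_{A-j}\,(q)_j\,(q)_{A'-j}},
\]
which is the coefficient form of the quantum pentagon relation~\cite{FK}. For $q=e^{-1/N}$ each term is at most the sum. Take $j=\lfloor Nw\rfloor$, $A-j=\lfloor Nx\rfloor$ and $A'-j=\lfloor Ny\rfloor$. The Riemann sum $-N^{-1}\log(q)_{\lfloor Nx\rfloor}$ tends to $h(x)$, so the first inequality follows as $N\to\infty$. Letting $w\to\infty$ gives the second.
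\end{proof}

A \emph{load of order $k$} on a seed is a family of real numbers $\mu_\gamma\ge0$ which vanish unless $|\gamma|\le k$ and $\Omega_\gamma>0$. Given a load, put $\nu_i=\sum_\gamma\mu_\gamma\gamma_i$. The vectors $\mu_\gamma m_\gamma$ and $-\nu_im_i$ sum to zero. Arranged by direction they are the edges of a convex polygon $P$, possibly degenerate.

\begin{theorem}[The dilogarithm inequality]\label{thm:entropy}
Every load on every seed satisfies
\begin{equation}\label{eq:entropy}
\sum_\gamma s(\Omega_\gamma,\mu_\gamma)\ \le\ \sum_i s(\Omega_i,\nu_i)+\Area(P).
\end{equation}
\end{theorem}

Say that a seed is \emph{$k$-good} if~\eqref{eq:entropy} holds for all its loads of order $k$. The proof is an induction on $k$, for which we need two lemmas.

\begin{lemma}[Elementary reductions]\label{lem:red}
\leavevmode
\begin{enumerate}
\item The seed $((1,0),1),\,((0,1),1)$ is $k$-good for all $k$.
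\item Split a seed by replacing each $(m_i,n_i)$ with $n_i$ copies of $(m_i,1)$. If the split seed is $k$-good, so is the original.
\item Suppose that $d=|\det(m_1,m_2)|\ne0$. The seed $(m_1,n_1),(m_2,n_2)$ is $k$-good if the seed $((1,0),d\Omega_1),\,((0,1),d\Omega_2)$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the outgoing charges are $e_1$, $e_2$ and $e_1+e_2$, each of weight one. Load them with $x$, $y$ and $w$. Then $\nu=(x+w,y+w)$ and $\Area(P)=(x+w)(y+w)-w^2/2$, so~\eqref{eq:entropy} is the first inequality of Lemma~\ref{lem:pent}.

In (2), identifying the variables of the copies shows that $\Omega_\gamma$ is the sum of the weights of the charges lying over $\gamma$. Share $\mu_\gamma$ among these charges in proportion to their weights. This changes neither $P$ nor the left side of~\eqref{eq:entropy}. Now apply~\eqref{eq:super} on the right side.

In (3) the numbers $d\Omega_i$ are integers. Crossing the factor of charge $\gamma$ sends $x^u$ to $x^u(1+t^\gamma x^{m_\gamma})^{\pm\Omega_\gamma\det(m_\gamma,u)}$. Restrict these automorphisms to the lattice $\ZZ m_1+\ZZ m_2$, whose own determinant form is $\pm\det/d$. By uniqueness of the consistent completion, the second seed has weights $d\Omega_\gamma$. Give it the load $d\mu_\gamma$. Its polygon is the image of $dP$ under a linear map of determinant $\pm1/d$. Hence every term of~\eqref{eq:entropy} is multiplied by $d$.
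\end{proof}

\begin{lemma}[Moving the lines apart]\label{lem:perturb}
Let $k\ge2$ and suppose that every seed is $(k-1)$-good. Consider a seed with all $n_i=1$ in which each pair of non-parallel lines is $k$-good. Then this seed is $k$-good.
\end{lemma}

\begin{proof}
Choose real numbers $\theta_i$ linearly independent over $\QQ$. For $m_\gamma\neq 0$ put
\[
\ell_\gamma=\Big\{v\in\RR^2:\det(m_\gamma,v)=\sum\theta_i\gamma_i\Big\}.
\]
Move the $i$th line to $\ell_{e_i}$. Working modulo monomials in the $t_i$ of degree greater than $k$, add outgoing rays order by order at every point where walls cross, until the diagram is consistent. The result is a finite planar graph. The equation of $\ell_\gamma$ is linear in $\gamma$, so by induction every factor of charge $\gamma$ lies on $\ell_\gamma$.

By a \emph{strand} we mean an edge of this graph together with a charge $\gamma$ which has non-zero weight on that edge. It is directed by $-m_\gamma$. The strands entering a vertex $v$ form a seed, whose weights we denote by $\Omega^v_\delta$. If these strands have charges $\gamma_e$, the diagram near $v$ is obtained from the completion of this seed by substituting $t_e=t^{\gamma_e}$. Thus the strand of charge $\gamma$ leaving $v$ has weight
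\begin{equation}\label{eq:local}
\sum_{\gamma(\delta)=\gamma}\Omega^v_\delta,\qquad\text{where }\gamma(\delta)=\sum_e\delta_e\gamma_e .
\end{equation}
Induction on $|\gamma|$ shows that all exponents are non-negative integers, so these are indeed seeds. Seen from far away the graph is the completion of the original seed, by uniqueness. So for $|\gamma|\le k$ and $\Omega_\gamma>0$ exactly one strand of charge $\gamma$ goes out to infinity, and its weight is $\Omega_\gamma$.

Given a load $\mu$ of order $k$, we assign a mass to every strand. The strand of charge $\gamma$ going out to infinity receives $\mu_\gamma$. At a vertex $v$, share the mass of each outgoing strand among the $\delta$ in~\eqref{eq:local} in proportion to $\Omega_\delta^v$. This defines a load $\mu^v$ on the seed at $v$. The incoming strand $e$ then receives the mass $\sum_\delta\mu^v_\delta\delta_e$. This number depends only on the next strand of the same charge and on strands of higher degree. So the masses are well defined, by descending induction on $|\gamma|$ and then backwards along $\ell_\gamma$. The sum of mass times charge is conserved at each vertex. Hence the strand coming in from infinity along $\ell_{e_i}$ has mass $\nu_i$.

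We claim that each load $\mu^v$ satisfies~\eqref{eq:entropy}. Suppose first that $v$ lies on at most one of the original lines, so that at most one incoming strand has degree one. If $\mu_\delta^v>0$ and $|\delta|\ge2$, then $\delta$ involves two different strands, and so $|\delta|\le|\gamma(\delta)|-1\le k-1$. Thus $\mu^v$ has order $k-1$ and the claim holds.

Suppose instead that $v$ lies on $\ell_{e_i}$ and $\ell_{e_j}$. These lines are not parallel, by the choice of $\theta$. If $v\in\ell_\gamma$, write $m_\gamma=cm_i+c'm_j$ with $c,c'\in\QQ$. Then $\theta$ annihilates $\gamma-ce_i-c'e_j$, so $\gamma=ce_i+c'e_j$. The walls with such charges are found by setting all other variables to zero. Apart from the two lines they therefore start at $v$. So the seed at $v$ consists of these two lines, and it is $k$-good by hypothesis.

Now add the inequalities for all vertices. By the equality case of~\eqref{eq:super}, the left side at $v$ is the sum of $s(\text{weight},\text{mass})$ over the strands leaving $v$. The bounded strands cancel, and a line containing no vertex contributes equally to both sides. We are left with
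\[
\sum_\gamma s(\Omega_\gamma,\mu_\gamma)\le\sum_is(\Omega_i,\nu_i)+\sum_v\Area(P_v),
\]
where $P_v$ is the polygon of $\mu^v$.

Finally, give each edge the multiplicity $\sum(\text{mass})\,\|m_\gamma\|$, summed over its strands, with $\|\cdot\|$ the Euclidean norm. Conservation of charge says that the graph is balanced. Hence there is a convex piecewise linear function on $\RR^2$ whose gradient jumps across each edge by this amount. Up to translation and a quarter turn, its subdifferential at $v$ is $P_v$ and the union of all its subdifferentials is $P$. The subdifferentials at distinct vertices have disjoint interiors, and the remaining ones are finitely many segments and points. So $\sum_v\Area(P_v)=\Area(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Every seed is $1$-good, because areas are non-negative. Suppose that every seed is $(k-1)$-good. Lemma~\ref{lem:red}(1), Lemma~\ref{lem:perturb} and Lemma~\ref{lem:red}(2) show that each seed $((1,0),n_1),((0,1),n_2)$ is $k$-good. By Lemma~\ref{lem:red}(3) so is each seed consisting of two non-parallel lines. A second use of Lemma~\ref{lem:perturb} and Lemma~\ref{lem:red}(2) shows that every seed is $k$-good.
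\end{proof}

\section{Bounding curve counts}\label{sec:counts}

Let $W$ be a finite set of wall classes. We say that a toric blow-up $Y'$ \emph{carries} $W$ if its rays include those of all classes in $W$.

\begin{theorem}[The inequality on the surface]\label{thm:surface}
For $\beta\in W$ let $\lambda_\beta\ge0$, and put $A=\sum\Omega_\beta\lambda_\beta\,\beta$. Then
\[
\sum_{\beta\in W}\Omega_\beta\,\sigma(\lambda_\beta)\le\tfrac12A^2+Q\,\zeta(2).
\]
\end{theorem}

\begin{proof}
Extend $\lambda$ by zero to all wall classes, and put $c_j=\lambda_{E_j}$. Apply Theorem~\ref{thm:entropy} to the seed $(u_j,1)$ with the load $\mu_\gamma=\Omega_\gamma\lambda_{\beta_\gamma}$. The nef toric class $\overline A=\sum\mu_\gamma\overline\beta_\gamma$ has moment polygon $P$, up to a quarter turn. Hence $\overline A^2=2\Area(P)$. Also $A=\overline A-\sum(\nu_j-c_j)E_j$. Therefore
\begin{align*}
\sum\Omega_\beta\sigma(\lambda_\beta)
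&\le\tfrac12\overline A^2+\sum_j\big(\sigma(\nu_j)+\sigma(c_j)\big)\\
&=\tfrac12A^2+\sum_j\big(h(\nu_j)+h(c_j)-\nu_jc_j\big).
\end{align*}
Each of the last $Q$ summands is at most $\zeta(2)$ by Lemma~\ref{lem:pent}.
\end{proof}

The case of a single class gives a bound of the shape familiar from the Yau--Zaslow formula. In Section~\ref{sec:elliptic} we shall see that the constant in the exponent cannot be lowered.

\begin{corollary}[Growth of the wall exponents]\label{cor:growth}
Let $\beta$ be a wall class and put $g=\max(\beta^2,0)+1$. Then
\[
n_\beta\le k_\beta\sqrt Q\,\exp\Big(\pi\sqrt{Qg/3}\Big).
\]
\end{corollary}

\begin{proof}
We may assume that $\Omega=\Omega_\beta\ge1$. From $e^x-1\le xe^x$ we get $\sigma(\lambda)\ge\lambda-\lambda\log\lambda-\lambda^2/2$. Theorem~\ref{thm:surface} with $\lambda=y/\Omega$ now gives
\[
\log\Omega\le\log(y/e)+\frac{gy}2+\frac{Q\zeta(2)}y\qquad(y>0).
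\]
Take $y=\sqrt{2Q\zeta(2)/g}$, which is less than $e\sqrt Q$.
\end{proof}

For convergence we need the Legendre transform of Theorem~\ref{thm:surface}. Put
\[
\phi(\varepsilon)=\int_\varepsilon^\infty\log(1+e^{-x})\,dx=-\operatorname{Li}_2(-e^{-\varepsilon}).
\]
For a real class $L$ on a toric blow-up carrying $W$, define
\[
\Psi_W(L)=\tfrac12L^2+\sum_{\beta\in W}\Omega_\beta\,\phi(L\cdot\beta),\qquad
G_W(L)=L-\sum_{\beta\in W}\Omega_\beta\log(1+e^{-L\cdot\beta})\,\beta .
\]
Thus $\Psi_W$ is the volume corrected by the curves in $W$, and $G_W$ is its gradient with respect to the intersection form.

\begin{corollary}[The volume controls its gradient]\label{cor:grad}
For every $L$ we have
\[
\Psi_W(L)-Q\zeta(2)\le\tfrac12\,G_W(L)^2 .
\]
\end{corollary}

\begin{proof}
If $\lambda=\log(1+e^{-\varepsilon})$, then $\sigma(\lambda)=\varepsilon\lambda+\phi(\varepsilon)$. Indeed, both sides have derivative $\varepsilon$ with respect to $\lambda$ and tend to zero with $\lambda$. Theorem~\ref{thm:surface} with $\lambda_\beta=\log(1+e^{-L\cdot\beta})$ therefore reads
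\[
L\cdot A+\sum\Omega_\beta\phi(L\cdot\beta)\le\tfrac12A^2+Q\zeta(2).
\]
Since $G_W(L)=L-A$, this is the claim.
\end{proof}

\section{Finding admissible classes}\label{sec:admissible}

We first solve a finite part of~\eqref{eq:adm}. Let $Y'$ carry $W$, and let $W_\rho$ be the set of classes in $W$ attached to $\rho$. A \emph{$W$-solution for $\omega$} on $Y'$ is a class $L=\omega+\sum a_\rho D_\rho$ such that
\begin{equation}\label{eq:Wsol}
G_W(L)\cdot D_\rho=L\cdot D_\rho-\sum_{\beta\in W_\rho}n_\beta\log(1+e^{-L\cdot\beta})\ \ge\ 0
\end{equation}
for every ray $\rho$ of $Y'$. Fix an increasing sequence of finite sets $W_k$ which exhausts the wall classes. Fix also a tower of toric blow-ups $Y_k$, with $Y_k$ carrying $W_k$, which exhausts the rational rays.

\begin{lemma}[Passing to the limit]\label{lem:limit}
Let $\omega_k\to\omega$, and let $L_k=\omega_k+\sum a^k_\rho D_\rho$ be a $W_k$-solution on $Y_k$ for all large $k$. If for each $\rho$ the sequence $a_\rho^k$ is bounded, then $\omega$ is admissible.
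\end{lemma}

\begin{proof}
Pass to a diagonal subsequence along which each $a_\rho^k$ converges, say to $a_\rho$. Fix a finite set $W$ and a toric blow-up $Y'$ carrying it. For large $k$ the pushforward of $L_k$ to $Y'$ is a $W$-solution, by~\eqref{eq:push}. Hence so is the limit. Taking the supremum over all $W$ carried by $Y'$ gives~\eqref{eq:adm}.
\end{proof}

\begin{proposition}[Large corrected volume implies admissibility]\label{prop:exist}
Suppose that for some finite set $V$ of wall classes, possibly empty,
\[
\Psi_{V}(\omega)>Q\zeta(2)\qquad\text{and}\qquad G_{V}(\omega)\cdot H>0 .
\]
Then $\omega$ lies in the interior of the set of admissible classes.
\end{proposition}

\begin{proof}
The hypotheses are open conditions, so it is enough to prove that $\omega$ is admissible. Put $c=\Psi_V(\omega)$. Let $W\supset V$ be finite and let $Y'$ carry $W$. Wherever $\Psi_W\ge c$, Corollary~\ref{cor:grad} gives $G_W^2>0$, and then $G_W\cdot H\ne0$ by the Hodge index theorem.

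The function $t\mapsto\Psi_V(\omega+tH)$ is convex and has positive derivative at $0$. Since $\Psi_W\ge\Psi_V$, it follows that $\Psi_W(\omega+tH)\ge c$ for all $t\ge0$. So $G_W(\omega+tH)\cdot H$ does not vanish for $t\ge0$. It is positive for large $t$, because $H\cdot\beta\ge0$ for all wall classes. Therefore $G_W(\omega)\cdot H>0$.

Consider the closed set
\[
R=\Big\{L=\omega+\sum a_\rho D_\rho\ :\ a_\rho\le0,\quad\Psi_W(L)\ge c,\quad G_W(L)\cdot H\ge0\Big\}.
\]
It contains $\omega$, and $G_W(L)$ lies in the positive cone for every $L\in R$. Wall classes are effective, so for any nef class $H'$ on $Y'$ we have
\begin{equation}\label{eq:apriori}
0\le G_W(L)\cdot H'\le\omega\cdot H'-\sum|a_\rho|\,D_\rho\cdot H' .
\end{equation}
Taking $H'$ ample shows that $R$ is compact. Let $L$ maximise $\Psi_W$ on $R$. If $G_W(L)\cdot D_\rho<0$ for some $\rho$, then for small $\epsilon>0$ the class $L-\epsilon D_\rho$ lies in $R$ and has a larger value of $\Psi_W$. This is impossible, so $L$ is a $W$-solution.

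Apply this to $W_k$ and $Y_k$ for large $k$. Given $\rho$, let $H'$ be the pullback of an ample class on one fixed toric blow-up containing $D_\rho$. Then~\eqref{eq:apriori} bounds $a^k_\rho$ independently of $k$, and Lemma~\ref{lem:limit} applies.
\end{proof}

\section{Summing the broken lines}\label{sec:sum}

Condition~\eqref{eq:adm} says that $z^{D_\rho}f_\rho\le1$ at $z=e^{-L}$. The choices open to a broken line at each ray can therefore be treated as probabilities.

\begin{proposition}[Theta functions converge]\label{prop:sum}
Let $\omega$ lie in the interior of the set of admissible classes. Then there is a cotangent vector $\xi$ at $b$ and a neighbourhood of $(\omega,\xi)$ on which, for every $p$, the series
\[
\sum_lc_l\,e^{-\omega'\cdot\beta_l+\langle\xi',m_l\rangle}
\]
over the broken lines for $p$ converges uniformly in $(\omega',\xi')$. Moreover $\omega\in\Dom$, and~\eqref{eq:product} holds over this neighbourhood as an identity of absolutely convergent series.
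\end{proposition}

\begin{proof}
Write $\omega=\omega_0+2\delta H$ with $\delta>0$ and $\omega_0$ admissible, and let $(a_\rho)$ be as in~\eqref{eq:adm} for $\omega_0$. Fix $p\ne0$ and a toric blow-up $Y'$ with $n$ rays, including the ray of $p$. Let $a$ be the function on $B$ which is linear on the cones of $Y'$ and has $a(v_\rho)=a_\rho$. Let $\xi_{Y'}$ be its differential at $b$. Put $D_a=\sum a_\rho D_\rho$ and $L=\omega_0+D_a$.

For the moment consider only the broken lines which bend on rays of $Y'$. Along such a line the quantity $\langle da,m\rangle$ starts at $a(p)$. At the $j$th crossing it drops by $k_jD_a\cdot D_{\rho_j}$ because $da$ jumps, and by $D_a\cdot\beta_j$ because $m$ jumps. Hence
\begin{equation}\label{eq:telescope}
\langle\xi_{Y'},m_l\rangle=a(p)-D_a\cdot\beta'_l,
\end{equation}
and so
\[
c_l\,e^{-\omega_0\cdot\beta_l+\langle\xi_{Y'},m_l\rangle}=e^{a(p)}\prod_{j=1}^Nc_j\,e^{-L\cdot(k_jD_{\rho_j}+\beta_j)} .
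\]
The integer $k_j$ is determined by the earlier selections. The sum of the $j$th factor over all possible $j$th selections is
\[
\big(e^{-L\cdot D_{\rho_j}}f_{\rho_j}(e^{-L})\big)^{k_j}\le1 .
\]
So the lines with a given sense and a given number $N$ of crossings contribute at most $e^{a(p)}$ in total. For a given sense, the endpoint determines $N$ modulo $n$. A line with $N$ crossings meets every ray at least $\lfloor N/n\rfloor$ times, so $H\cdot\beta_l\ge\lfloor N/n\rfloor$. Therefore
\begin{equation}\label{eq:thetabound}
\sum_lc_l\,e^{-(\omega_0+\delta H)\cdot\beta_l+\langle\xi_{Y'},m_l\rangle}\le\frac{2e^{a(p)}}{1-e^{-\delta}} .
\end{equation}
The right side does not depend on $Y'$.

By Lemma~\ref{lem:straight} there are three broken lines whose final exponents positively span the tangent plane at $b$. Applying~\eqref{eq:thetabound} to each of them shows that the sequence $\xi_{Y_k}$ is bounded. Let $\xi$ be a limit point. Any finite set of broken lines is counted in~\eqref{eq:thetabound} for all large $k$. So~\eqref{eq:thetabound} holds with $\xi$ in place of $\xi_{Y'}$ and with the sum taken over all broken lines for $p$.

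The identity~\eqref{eq:telescope} holds for any piecewise linear $a$. Apply it with $D_a$ the pullback of either boundary curve of $Y$ whose ray bounds the cone containing $b$. We find that each coordinate of $m_l$ is a constant depending on $p$ minus one of the degrees $D_i\cdot\beta_l$. Any norm on $\Pic(Y)_\RR$ is bounded on effective classes by a multiple of the $H$-degree. Hence
\[
\|\beta_l\|+\|m_l\|\le C_p+C\,H\cdot\beta_l,
\]
with $C$ independent of $p$. The remaining factor $e^{-\delta H\cdot\beta_l}$ therefore absorbs any sufficiently small change in $(\omega,\xi)$, the size allowed being independent of $p$. This proves the first claim.

Both sides of~\eqref{eq:product} have non-negative coefficients, so the right side converges wherever the left side does. No $\vartheta_{r,b}$ is zero, by Lemma~\ref{lem:straight}. Hence every $\alpha_{pq}^r$ converges on the same neighbourhood of $\omega$.
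\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Proposition~\ref{prop:exist} with $V$ empty and then Proposition~\ref{prop:sum}. The set $\Dom$ is stable under adding boundary classes.
\end{proof}

\section{Locating the boundary of the domain}\label{sec:boundary}

The obstruction to convergence comes from broken lines which wind periodically about the origin.

\begin{definition}
Let $Y'$ be a toric blow-up with rays $\rho_i$, $i\in\ZZ/n$, in cyclic order. A \emph{loop} consists of integers $k_i>0$ and terms $c_iz^{\beta_i}$ of $f_{\rho_i}^{k_i}$ such that $\Gamma=\sum(k_iD_i+\beta_i)$ has degree zero on every $D_i$. Its \emph{value} at $\omega$ is $e^{-\omega\cdot\Gamma}\prod c_i$.
\end{definition}

\begin{lemma}[Loops give geometric series]\label{lem:loop}
If every $\alpha_{pq}^0$ converges at $\omega$, then every loop has value less than one at $\omega$.
\end{lemma}

\begin{proof}
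The equation $\Gamma\cdot D_i=0$ reads $k_{i-1}+D_i^2k_i+k_{i+1}+\beta_i\cdot D_i=0$. It says that a line which reaches $\rho_i$ with exponent $k_iv_{i-1}-k_{i-1}v_i$ and selects $c_iz^{\beta_i}$ leaves with exponent $k_{i+1}v_i-k_iv_{i+1}$. All the $k_i$ are positive, so each such segment runs from one side of its cone to the other.

Number the rays so that $b$ lies between $\rho_0$ and $\rho_1$, and put $m=k_1v_0-k_0v_1$. By Lemma~\ref{lem:straight} there are broken lines $l$ and $l'$, for some $p$ and $q$, with final exponents $m$ and $-m$. Trace the loop backwards from $b$ for $N$ full turns, ending on the ray through $b$. Attach a rescaled copy of $l$ there. This gives a broken line $l_N$ for $p$ with final exponent $m$.

No broken line has exponent zero, so by~\eqref{eq:product} the series $\alpha_{pq}^0$ is the coefficient of $x^0$ in $\vartheta_{p,b}\vartheta_{q,b}$. The pair $(l_N,l')$ contributes a fixed positive constant times the $N$th power of the value of the loop. These contributions must have a finite sum.
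\end{proof}

\begin{lemma}[Compactness in the definite case]\label{lem:compact}
Suppose that $D$ is negative definite. Fix a toric blow-up $Y'$ and $c\in\RR$, and let $\omega$ range over a bounded set. Then the classes $L=\omega+\sum a_iD_i$ on $Y'$ which satisfy
\[
L\cdot D_i\ge-c+\sum_{u_j\in\rho_i}\log(1+e^{-L\cdot E_j})\qquad\text{for all }i
\]
form a bounded set. If $\omega=0$ and $c=0$ there are none.
\end{lemma}

\begin{proof}
The matrix $(-D_i\cdot D_j)$ is positive definite with non-positive entries off the diagonal, so its inverse has non-negative entries. The inequalities $L\cdot D_i\ge-c$ therefore bound the $a_i$ from above. They give $a_i\le0$ if $\omega=0$ and $c=0$.

The class $\overline D_i=D_i+\sum_{u_j\in\rho_i}E_j$ is the pullback of a toric curve, and
\[
L\cdot\overline D_i\ge-c+\sum_{u_j\in\rho_i}\log(1+e^{L\cdot E_j}).
\]
Choose $h_i>0$ such that $\overline H=\sum h_i\overline D_i$ is the pullback of an ample toric class. Then $\overline H\cdot D_i>0$ for all $i$. A toric boundary is not negative definite, so $Q\ge1$ and
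\[
\omega\cdot\overline H+\sum a_i\,\overline H\cdot D_i>-c\sum h_i .
\]
Together with the upper bounds, this bounds the $a_i$ from below. It is a contradiction if $\omega=0$ and $c=0$.
\end{proof}

\begin{proposition}[Convergence implies admissibility]\label{prop:converse}
Suppose that $D$ is negative definite and that every loop has value less than one at $\omega$. Then $\omega$ is admissible.
\end{proposition}

\begin{proof}
Let $W$ be a finite set of wall classes containing all the $E_j$, and let $Y'$ carry $W$. We show that there is a $W$-solution. For $L=\omega+\sum a_iD_i$ put $g_i(a)=-G_W(L)\cdot D_i$. Expand
\[
\prod_{\beta\in W_{\rho_i}}(1+z^\beta)^{n_\beta}=\sum_r w_{ir}z^{\beta_{ir}},\quad w_{ir}>0,
\qquad\text{so that}\qquad
e^{g_i}=\sum_r w_{ir}\,e^{-L\cdot(D_i+\beta_{ir})}.
\]
By Lemma~\ref{lem:compact} the function $\max_ig_i$ attains a minimum $M$. We must show that $M\le0$.

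At a minimum point, zero lies in the convex hull of the gradients of those $g_i$ which equal $M$. So there are $\kappa_i\ge0$, vanishing unless $g_i=M$, with $\sum\kappa_i=1$ and $\sum\kappa_i\nabla g_i=0$. Put
\[
\kappa_{ir}=\kappa_i\,w_{ir}\,e^{-L\cdot(D_i+\beta_{ir})-g_i},\qquad
\Gamma=\sum_{i,r}\kappa_{ir}(D_i+\beta_{ir}).
\]
Then $\sum_r\kappa_{ir}=\kappa_i$, and the gradient condition says that $\Gamma\cdot D_j=0$ for all $j$. If $\kappa_i=0$, then $0=\Gamma\cdot D_i=\kappa_{i-1}+\kappa_{i+1}$, and going round the cycle every $\kappa_j$ would vanish. So all the $\kappa_{ir}$ are positive. Since $L\cdot\Gamma=\omega\cdot\Gamma$, we have
\[
J(\kappa):=\sum_{i,r}\kappa_{ir}\log\frac{w_{ir}\kappa_i}{\kappa_{ir}}-\omega\cdot\Gamma=\sum_i\kappa_ig_i=M .
\]

Suppose that $M>0$. Regard $\kappa_i$, $\Gamma$ and $J$ as functions of the $\kappa_{ir}$. Then $J$ is continuous and homogeneous of degree one, and the equations $\Gamma\cdot D_j=0$ are linear over $\QQ$. So we may replace the $\kappa_{ir}$ by positive integers which solve these equations and still have $J(\kappa)>0$. For $N\ge1$ take $k_i=N\kappa_i$ and $\beta_i=N\sum_r\kappa_{ir}\beta_{ir}$. The coefficient of $z^{\beta_i}$ in $f_{\rho_i}^{k_i}$ is at least
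\[
(N\kappa_i)!\,\prod_r\frac{w_{ir}^{N\kappa_{ir}}}{(N\kappa_{ir})!}.
\]
By Stirling's formula these data form a loop of value at least $e^{NJ(\kappa)+o(N)}$. For large $N$ this contradicts the hypothesis. Hence $M\le0$.

We now have a $W_k$-solution on $Y_k$ for all large $k$. By~\eqref{eq:push}, its pushforward to a fixed toric blow-up satisfies the inequalities of Lemma~\ref{lem:compact} with $c=0$. So each sequence $a_\rho^k$ is bounded, and Lemma~\ref{lem:limit} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Proposition~\ref{prop:sum} shows that the interior of the admissible set lies in $\Dom$, and that (2) follows from (1). For the reverse inclusion we consider the three cases.

If $D$ is not negative semi-definite, some real boundary class $Z$ lies in the positive cone. For any $\omega$ and large $t$, Proposition~\ref{prop:exist} applies to $\omega+tZ$ with $V$ empty. So every class is admissible.

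Suppose that $D$ is negative semi-definite but not definite. The kernel of its intersection matrix is spanned by a divisor $F=\sum k_iD_i$ with positive integers $k_i$. If $\omega\cdot F>0$, then Proposition~\ref{prop:exist} applies to $\omega+tF$ for large $t$. If $\omega\cdot F\le0$, then the $k_i$ together with the constant terms of the wall functions form a loop of value at least one. By Lemma~\ref{lem:loop}, both sets in (1) equal $\{\omega\cdot F>0\}$.

If $D$ is negative definite, Lemma~\ref{lem:loop} and Proposition~\ref{prop:converse} give the reverse inclusion and the first claim of (3). Lemmas~\ref{lem:limit} and~\ref{lem:compact} show that the admissible set is closed, and Lemma~\ref{lem:compact} shows that it does not contain $0$.
\end{proof}

\section{Returning to rational elliptic surfaces}\label{sec:elliptic}

Let $X$, $\Sigma$ and $F$ be as in Theorem~\ref{thm:C}, with the $I_n$ fibre as boundary. This pair has charge $12-n$. The classes $\Sigma+jF$ have contact order one, so for them $n_\beta=N_\beta$. These invariants are known~\cite[Theorem 7.3]{Miz}:
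\begin{equation}\label{eq:BL}
\sum_{j\ge0}n_{\Sigma+jF}\,q^j=\prod_{i\ge1}(1-q^i)^{-(12-n)} .
\end{equation}
This is the count of Bryan and Leung~\cite{BL} with the covers of the boundary fibre left out, as in~\cite[\S5]{Bar}. The Hardy--Ramanujan estimate gives
\[
\log n_{\Sigma+jF}\sim\pi\sqrt{2(12-n)j/3}\qquad(j\to\infty),
\]
while $(\Sigma+jF)^2=2j-1$. So the exponent in Corollary~\ref{cor:growth} is attained asymptotically.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $E$ be the exceptional curve of $Y\to X$. Then $F=D+E$ lies in $D^\perp$, and $D^2=-1$ and $D\cdot E=1$. We compute
\[
\omega_\tau\cdot F=\omega_\tau\cdot E=\tau,\qquad
\omega_\tau\cdot\Sigma=\frac c{2\tau}+O(\tau),\qquad
\omega_\tau^2=c+O(\tau^2).
\]
A seed for $Y$ is obtained from a seed for $X$ by adding one line, corresponding to $E$. Setting its variable to zero in~\eqref{eq:walls} shows that the wall classes of $X$ pull back to wall classes of $Y$ with the same exponents. In addition $E$ is a wall class with $\Omega_E=1$.

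Suppose that $c/2>(Q-1)\zeta(2)$. Take $V=\{E\}$ and $L=\omega_\tau-tD$. The inversion formula $\phi(t)+\phi(-t)=t^2/2+\zeta(2)$ gives
\[
\Psi_V(L)=\tfrac12(\omega_\tau^2-t^2)+\phi(\tau-t)\ \longrightarrow\ \tfrac c2+\zeta(2)-\phi(t)\qquad(\tau\to0).
\]
Fix $t$ so large that this limit exceeds $Q\zeta(2)$. As $\tau\to0$ we have $G_V(L)=\frac c{2\tau}F+O(1)$, which eventually has positive degree against a fixed ample class on a toric blow-up. Propositions~\ref{prop:exist} and~\ref{prop:sum} show that $L$, and hence $\omega_\tau$, lies in $\Dom$ for small $\tau$.

Now suppose that $c/2<(Q-1)\zeta(2)$ and that $\omega_\tau$ is admissible. Let $L=\omega_\tau+\sum a_iD_i$ satisfy~\eqref{eq:adm} on $Y$. Since $\omega_\tau\in D^\perp$ and $L\cdot D_i\ge0$, negative definiteness gives $a_i\le0$. Hence $L\cdot\Sigma\le\omega_\tau\cdot\Sigma$, while $L\cdot F=\tau$. Add the inequalities~\eqref{eq:adm} over the components of $D$, keeping only the classes $E$ and $\Sigma+jF$. This gives
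\[
\tau-L\cdot E=L\cdot D\ge\log(1+e^{-L\cdot E})+\sum_jn_{\Sigma+jF}\log\big(1+e^{-\omega_\tau\cdot\Sigma-j\tau}\big).
\]
The first logarithm is at least $-L\cdot E$. For small $\tau$ we have $\omega_\tau\cdot\Sigma\ge0$, and $\log(1+y)\ge y/2$ for $0\le y\le1$. So by~\eqref{eq:BL},
\[
\tau\ \ge\ \tfrac12\,e^{-\omega_\tau\cdot\Sigma}\prod_{i\ge1}(1-e^{-i\tau})^{-(Q-1)}
=\exp\frac{(Q-1)\zeta(2)-c/2+o(1)}{\tau}.
\]
This fails for all small $\tau$. For such $\tau$ the class $\omega_\tau$ is not admissible, and Theorem~\ref{thm:B}(3) gives a divergent structure constant.
\end{proof}

\section*{Further questions}

We have not proved a converse to Proposition~\ref{prop:exist}. Theorem~\ref{thm:C} shows that its criterion is asymptotically exact in one limit. It is natural to ask whether every class in $\Dom$ satisfies it after adding a boundary class on some toric blow-up. The boundary of $\Dom$ would then be the locus where the corrected volume falls to $Q\zeta(2)$, which in the language of the Gamma conjecture should be where the central charge of $\mathcal{O}_Y$ vanishes.

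A second question concerns the fibres. When $D$ is negative definite a product of theta functions is in general an infinite sum. Theorem~\ref{thm:B} realises the algebra by holomorphic functions on open subsets of a torus, but does not describe the fibres globally. One would like to compare them, over the whole of $\Dom$, with the Milnor fibres of the dual cusp.

\end{document}
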